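# The von Neumann algebra of a lattice remembers the real rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda<H$ and $\Gamma<G$ be lattices in semisimple Lie groups. We prove that if $L(\Lambda)$ embeds into an amplification of $L(\Gamma)$, then $\operatorname{rk}_{\mathbb R}H\le \operatorname{rk}_{\mathbb R}G$. In particular, the II$_1$ factors $L(\mathrm{PSL}_n(\mathbb Z))$, $n\ge2$, are pairwise non-isomorphic. We also prove that the factors of lattices in simple Lie groups are prime, and that in higher rank their finite and infinite tensor products have unique prime factorization.

## 1. Introduction

In this paper a *simple group* is a connected noncompact simple real Lie group with finite centre, and $\operatorname{rk}$ is the real rank. The groups
$$G=\prod_{j\in J}G_j,\qquad H=\prod_{i\in I}H_i$$
are finite products of simple groups. We write pmp for "probability measure preserving".

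### The problems and previous results

Connes' rigidity conjecture for higher rank lattices predicts that, for irreducible lattices in centre-free groups of rank at least two, $L(\Lambda)\cong L(\Gamma)$ implies $H\cong G$ (see [Co82, HI25]). The version for arbitrary ICC property (T) groups was recently disproved (see [W26]). The basic test case for lattices is whether $L(\mathrm{PSL}_n(\mathbb Z))$ depends on $n\ge3$. To my knowledge, no two of these factors had been distinguished. The best previous results are the following.

- Cowling and Haagerup [CH89] recovered $n$ from the factor of a lattice in the rank one group $\mathrm{Sp}(n,1)$. Ozawa and Popa [OP04] recovered the number of factors in a product of hyperbolic groups or rank one lattices.
- Boutonnet and Houdayer [BH23] recovered the rank from the *inclusion* $L(\Gamma)\subset L^\infty(G/P)\rtimes\Gamma$. Houdayer and Ioana [HI25] recovered the Weyl group from a larger inclusion.
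- Boutonnet, Ioana and Peterson [BIP21] proved W\*-rigidity for crossed products by *compact actions* of higher rank lattices.

A second problem is prime factorization. Unique prime factorization was discovered in [OP04]. Isono [Is17] proved it for infinite tensor products with arbitrary states. His examples are free products and factors with condition (AO)$^+$ and the W\*CBAP, which excludes lattices in simple groups of higher rank. Primeness is known for irreducible lattices in products of rank one groups [DHI19], and for crossed products by free ergodic compact actions of higher rank lattices [IM19]. Isono and Marrakchi call primeness of $L(\Gamma)$ itself "a well-known and notoriously difficult open problem" [IM19].

### New results

**Theorem A.** *Let $\Lambda<H$ be a lattice, $\Gamma<G$ a discrete subgroup, and $\Gamma\curvearrowright Z$ a pmp action, possibly on one point. Suppose that for some $d$ there is a nonzero $*$-homomorphism*
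$$C^*_r(\Lambda)\to \mathbb M_d(\mathbb C)\otimes\big(L^\infty(Z)\rtimes\Gamma\big).$$
*This holds, for instance, if $L(\Lambda)$ embeds into an amplification of $L(\Gamma)$. Then there is a map $f:I\to J$ such that*
$$\sum_{i:\,f(i)=j}\operatorname{rk}H_i\le\operatorname{rk}G_j\qquad\text{for all } j\in J.\tag{1}$$
*In particular, $\operatorname{rk}H\le\operatorname{rk}G$.*

**Corollary B.** *Let $\Lambda<H$ and $\Gamma<G$ be lattices. Suppose that $L(\Lambda)$ and $L(\Gamma)$ are stably isomorphic, or more generally that crossed products by some pmp actions of $\Lambda$ and $\Gamma$ are. Then there is a rank-preserving bijection between the simple factors of $H$ and those of $G$. Moreover:*

1. *the factors $L(\mathrm{PSL}_n(\mathbb Z))$, $n\ge2$, are pairwise not stably isomorphic;*
2. *$L(\mathrm{SL}_m(\mathbb Z))$ embeds into $L(\mathrm{SL}_n(\mathbb Z))$ if and only if $m\le n$.*

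The next result extends Ozawa's solidity theorem [Oz04] from rank one to every rank.

**Theorem C.** *Let $\Gamma<G$ be discrete and put $r=\operatorname{rk}G$. If $Q_1,\dots,Q_r\subset L(\Gamma)$ are commuting von Neumann subalgebras without amenable direct summand, then $(Q_1\cup\dots\cup Q_r)'\cap L(\Gamma)$ is atomic.*

So $L(\Gamma)$ contains at most $r$ commuting nonamenable subfactors. The bound is attained for $\mathrm{Sp}_{2r}(\mathbb Z)\supset \mathrm{SL}_2(\mathbb Z)^r$.

A *tensor factor* of a factor $M$ is a subfactor $Q$ with $M=Q\bar\otimes Q^c$, where $Q^c=Q'\cap M$. As in [IM19], we write $Q_1\sim Q_2$ if $Q_1\bar\otimes \mathbb B(\ell^2)\otimes1$ and $Q_2\bar\otimes \mathbb B(\ell^2)\otimes1$ are unitarily conjugate in $M\bar\otimes\mathbb B(\ell^2)\bar\otimes\mathbb B(\ell^2)$.

**Theorem D.** *Let all the discrete groups below be lattices in simple groups with trivial centre.*

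1. *$L(\Gamma)$ is prime. So is $L^\infty(Z)\rtimes\Gamma$, for every ergodic pmp action.*
2. *Every tensor factor $Q$ of $L(\Gamma_1)\bar\otimes\cdots\bar\otimes L(\Gamma_n)$ satisfies $Q\sim\bar\otimes_{j\in E}L(\Gamma_j)$ for some $E\subset\{1,\dots,n\}$.*
3. *Let $(\Gamma_j)$ and $(\Lambda_i)$ be countable families of lattices in groups of rank at least two. Suppose that $\bar\otimes_i(L(\Lambda_i),\varphi_i)\cong\bar\otimes_j(L(\Gamma_j),\psi_j)$ for some faithful normal states. Then there is a bijection $f$ between the index sets such that $L(\Lambda_i)$ and $L(\Gamma_{f(i)})$ are stably isomorphic for all $i$.*

I do not prove the full conjecture $H\cong G$. For example, these results do not separate $\mathrm{SL}_3(\mathbb Z)$ from $\mathrm{PSp}_4(\mathbb Z)$. They also do not give primeness for irreducible lattices in non-simple groups.

### The method

The squared Fourier coefficients of a unitary in $L(\Gamma)$ define a probability measure on the symmetric space of $G$. Limits of such measures live on the Furstenberg compactification, whose strata have depth at most $\operatorname{rk}G$. We show that each further commuting nonamenable group pushes mass into a deeper stratum.

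The new ingredient is Proposition 3.1. On each stratum we twist the limiting bimodule by the boundary representation of the Levi subgroup. The original bimodule maps into the twisted one by *two different* isometries, one left modular and one right modular. Their overlap is the Harish-Chandra function of the Levi subgroup, which is strictly positive. If the mass stays in the stratum, this positivity produces an invariant vector, and that forces amenability.

Several ideas are borrowed.

- Playing an amenable boundary against the right regular representation goes back to Akemann–Ostrand [AO75] and Ozawa [Oz04].
- Partial flag varieties were used as boundary pieces in [BIP21].
- Normal parts of biduals are used in a similar way in [DKP23].
- Inducing to $H$ and using centralizers of singular elements comes from Margulis–Zimmer superrigidity [Zi84].
- Section 6 uses the flip idea of [IM19] and the induction of [OP04].

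## 2. The Furstenberg compactification

This section recalls classical material [Fu63, Mo64] in the form we need.

Fix an Iwasawa decomposition of $G$. Let $K$ be its maximal compact subgroup, $\mathfrak a$ its Cartan subspace, and $P$ the minimal parabolic subgroup. Let $\Delta=\bigsqcup_j\Delta_j$ be the set of simple restricted roots, so that $|\Delta_j|=\operatorname{rk}G_j$.

For $\Theta\subset\Delta$ put $\Theta_j=\Theta\cap\Delta_j$. Let $P_\Theta=L_\Theta A_\Theta N_\Theta$ be the Langlands decomposition of the standard parabolic subgroup for which $L_\Theta$ has simple roots $\Delta\setminus\Theta$. Thus $P_\emptyset=G$ and $P_\Delta=P$.

Put $Y=G/P$. Let $m_\Theta$ be the unique $(K\cap P_\Theta)$-invariant probability measure on $P_\Theta/P\subset Y$, and write $m=m_\emptyset$. Define
$$\mathcal X=\overline{Gm}\subset\operatorname{Prob}(Y),\qquad \mathcal X_\Theta=Gm_\Theta .$$
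The space $\mathcal X$ is compact and metrizable. All of these objects are products over $j\in J$.

Identify $\mathfrak a$ with $\mathbb R^\Delta$ using the simple roots. For $t\in[0,\infty]^\Delta$, let $\Theta(t)$ be the set of infinite coordinates, and let $t'$ be obtained by replacing those coordinates by $0$. Put $m_t=\exp(t')m_{\Theta(t)}$.

**Lemma 2.1.**

(a) *The map $(k,t)\mapsto km_t$ is a continuous surjection $K\times[0,\infty]^\Delta\to\mathcal X$, and $\mathcal X_\Theta=\{km_t:\Theta(t)=\Theta\}$.*

(b) *The support of $x=gm_\Theta$ determines both $\Theta$ and the point $q(x):=gP_\Theta\in G/P_\Theta$. Consequently*
$$\mathcal X=\bigsqcup_\Theta\mathcal X_\Theta,\qquad \overline{\mathcal X_\Theta}=\bigsqcup_{\Theta'\supset\Theta}\mathcal X_{\Theta'} .$$

(c) *Let $(\kappa_n)$ be probability measures on $G$, and let $\nu$ be a cluster point of their images under $g\mapsto gm$. If $\kappa_n(D)\to0$ for every compact $D\subset G$, then $\nu(\mathcal X_\emptyset)=0$. If the marginals on $G_j$ have this property, then $\nu(\mathcal X_\Theta)=0$ whenever $\Theta_j=\emptyset$.*

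*Proof.* (a) Let $t_n\in[0,\infty)^\Delta$ converge to $t$, and put $\Theta=\Theta(t)$. Almost every point of $Y$ is uniquely of the form $\bar n z$, with $\bar n$ in the unipotent group opposite to $N_\Theta$ and $z\in P_\Theta/P$. Conjugation by $\exp(t_n)$ contracts $\bar n$ to $e$, and $A_\Theta N_\Theta$ acts trivially on $P_\Theta/P$. Hence $\exp(t_n)\bar nz\to\exp(t')z$.

The map $\bar nz\mapsto z$ is $(K\cap P_\Theta)$-equivariant, so it sends $m$ to $m_\Theta$. Thus $m_{t_n}\to m_t$. Continuity follows because $[0,\infty)^\Delta$ is dense. The other claims follow from $G=KP_\Theta$ and the Cartan decompositions of $G$ and $L_\Theta$.

(b) The support is $gP_\Theta/P$, whose stabilizer is $gP_\Theta g^{-1}$. Standard parabolic subgroups are self-normalizing and pairwise non-conjugate. The rest follows from (a).

(c) By (a) and (b), $\mathcal X_\emptyset$ is open and the orbit map $G\to\mathcal X_\emptyset$ is proper. Test against $C_c(\mathcal X_\emptyset)$. For the second claim, apply the first to $G_j$. ∎

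### Half-densities

Fix $\Theta$ and a Borel map $\mathsf k:G/P_\Theta\to K$ with $\mathsf k(y)P_\Theta=y$. It defines a cocycle
$$\mathsf c(g,y)=\mathsf k(gy)^{-1}g\,\mathsf k(y)\in P_\Theta .$$
For $x\in\mathcal X_\Theta$, the measure $\mathsf k(q(x))^{-1}x$ belongs to $P_\Theta m_\Theta$. It is therefore a product measure equivalent to $m_\Theta=\bigotimes_j m_{\Theta_j}$. Let $\zeta_j(x)\in L^2(m_{\Theta_j})$ be the square root of the density of its $j$-th factor.

For $F\subset J$ put
$$\mathcal H_F=\bigotimes_{j\in F}L^2(m_{\Theta_j}),\qquad \zeta_F(x)=\bigotimes_{j\in F}\zeta_j(x).$$
Let $\sigma_F$ be the quasi-regular unitary representation of $P_\Theta$ on $\mathcal H_F$. Then $\zeta_F$ is a Borel map into the unit sphere of $\mathcal H_F$, and by construction
$$\sigma_F\big(\mathsf c(g,q(x))\big)\zeta_F(x)=\zeta_F(gx).\tag{2}$$
Define
$$\Xi_F(x)=\langle\zeta_F(x),\mathbf 1\rangle\in(0,1].$$
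This number does not depend on $\mathsf k$. Doing this for every $\Theta$ gives a strictly positive Borel function $\Xi_F=\prod_{j\in F}\Xi_{\{j\}}$ on $\mathcal X$, with $\Xi_\emptyset=1$.

**Lemma 2.2.** *Define $\Xi_F^\Theta$ on $\overline{\mathcal X_\Theta}$ as follows. It equals $\Xi_F$ on the strata $\mathcal X_{\Theta'}$ with $\Theta'_j=\Theta_j$ for all $j\in F$, and it equals $0$ on the other strata. Then $\Xi_F^\Theta$ is continuous.*

*Proof.* By the product structure we may assume that $G$ is simple and $F=J$. If $\Theta(t)=\Theta$, then
$$\Xi_J(km_t)=\langle\sigma_J(\exp t')\mathbf 1,\mathbf 1\rangle .$$
This is Harish-Chandra's function of $L_\Theta$, evaluated at the $L_\Theta$-component of $\exp t'$. It is continuous in $t'$ and tends to $0$ as $t'\to\infty$. So the pullback of $\Xi_J^\Theta$ to the compact set $K\times\{t:\Theta(t)\supset\Theta\}$ is continuous. By Lemma 2.1, $\overline{\mathcal X_\Theta}$ is a topological quotient of this set. ∎

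## 3. Limits of Fourier distributions

Let $\Gamma<G$ be discrete and let $\Gamma\curvearrowright Z$ be pmp. Put
$$B=\mathbb M_d(\mathbb C)\otimes L^\infty(Z),\qquad M=B\rtimes\Gamma ,$$
with canonical unitaries $u_\gamma$. Fix a nonzero projection $p\in M$, and scale the trace so that $\tau(p)=1$.

Let $\mathcal G$ be any group with a pmp action on a standard probability space $\Omega$. Put
$$\widetilde B=L^\infty(\Omega)\bar\otimes B,\qquad \widetilde M=L^\infty(\Omega)\bar\otimes M=\widetilde B\rtimes\Gamma .$$
Let $\alpha$ be the resulting action of $\mathcal G$ on $\widetilde M$. It is trivial on $M$. Suppose we are given a cocycle
$$w:\mathcal G\to\mathcal U(p\widetilde Mp),\qquad w_{gh}=w_g\alpha_g(w_h).$$
Its *Fourier distributions* are the probability measures
$$\mu_g=\sum_{\gamma\in\Gamma}\|E_{\widetilde B}(w_gu_\gamma^*)\|_2^2\;\delta_{\gamma m}\in\operatorname{Prob}(\mathcal X).$$

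For a subgroup $C<\mathcal G$, let $\mathcal L(C)$ be the closure of
$$\{(\mu_{ga})_{g\in\mathcal G}:a\in C\}$$
in the compact space $\operatorname{Prob}(\mathcal X)^{\mathcal G}$. If $\nu\in\mathcal L(C)$ and $a\in C$, then $(\nu_{ga})_g\in\mathcal L(C)$.

**Proposition 3.1.** *Let $S,C<\mathcal G$ be commuting subgroups. Let $\nu\in\mathcal L(C)$, $\Theta\subset\Delta$ and $F\subset J$.*

(i) *The number $\nu_h(\mathcal X_\Theta)$ does not depend on $h\in S$.*

(ii) *There are a unitary representation $U$ of $S$ and vectors $\eta_1,\eta_2$ such that*
$$\int_{\mathcal X_\Theta}\Xi_F\,d\nu_h=\langle U_h\eta_1,\eta_2\rangle\qquad(h\in S).$$
*If $S$ is a topological group and $h\mapsto w_h$ is $\|\cdot\|_2$-continuous on $S$, then $h\mapsto U_h\eta_1$ is continuous.*

(iii) *Suppose that $F=J$ and that $U$ has a nonzero invariant vector. Then there is a state $\psi$ on $L^\infty(\Omega)\otimes_{\min}\mathbb B(pL^2(M))$, normal on $L^\infty(\Omega)$ and on $pMp$, with the following property. If $h\in S$, $v\in\mathcal U(pMp)$, and $\chi\in L^\infty(\Omega)$ is a projection with $\alpha_h(\chi)w_h=\alpha_h(\chi)\otimes v$, then*
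$$\psi\big(\alpha_h(\chi)\otimes vRv^*\big)=\psi(\chi\otimes R)\qquad\text{for all }R\in\mathbb B(pL^2(M)).\tag{3}$$

*Proof.* **Step 1: the limiting bimodule.** Choose a net $(a_n)$ in $C$ such that $\mu_{ga_n}\to\nu_g$ for every $g$. Let $\mathcal K$ be the Hilbert space ultrapower of $L^2(\widetilde M)$ along a cofinal ultrafilter. Let $\widetilde M_0$ be the algebraic crossed product of $\widetilde B$ by $\Gamma$. For $z\in\widetilde M_0$ and $h\in S$, define operators on $\mathcal K$ by
$$\lambda(z)(\xi_n)=(z\xi_n),\qquad \rho(z)(\xi_n)=(\xi_n\alpha_{a_n}(z)),\qquad T_h(\xi_n)=(\alpha_h(\xi_n)).$$
Then $\lambda$ is a representation, $\rho$ is an anti-representation, and they commute. Since $S$ commutes with $C$,
$$T_h\lambda(z)T_h^*=\lambda(\alpha_h(z)),\qquad T_h\rho(z)T_h^*=\rho(\alpha_h(z)).\tag{4}$$
For $h\in S$ put $\xi^h=(w_{ha_n})_n\in\mathcal K$.

**Step 2: the position in $\mathcal X$.** The algebra $\ell^\infty(\Gamma)=C(\beta\Gamma)$ acts on $L^2(\widetilde M)$ by $\phi\cdot bu_\gamma=\phi(\gamma)bu_\gamma$, and hence it acts on $\mathcal K$. This action commutes with $\lambda(\widetilde B)$, $\rho(\widetilde B)$ and $T$. The unitaries $\lambda(u_\gamma)$ and $\rho(u_\gamma)$ implement left and right translation on $\beta\Gamma$.

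Let $\mathsf x:\beta\Gamma\to\mathcal X$ be the continuous extension of $\gamma\mapsto\gamma m$. For a bounded Borel function $\phi$ on $\mathcal X$, the spectral theorem gives an operator $\phi(\mathsf x)$ on $\mathcal K$. We have
$$\lambda(u_\gamma)^*\phi(\mathsf x)\lambda(u_\gamma)=\phi(\gamma\mathsf x),\qquad \langle\phi(\mathsf x)\xi^h,\xi^h\rangle=\int\phi\,d\nu_h .\tag{5}$$
Both identities are clear for continuous $\phi$, and so they hold for Borel $\phi$.

For each $\gamma\in\Gamma$ there is a constant $c$ with $c^{-1}m\le\gamma m\le cm$. Translating and passing to limits gives
$$c^{-1}\mathsf x(g)\le\mathsf x(g\gamma)\le c\,\mathsf x(g)\qquad(g\in\beta\Gamma).$$
So $\mathsf x(g)$ and $\mathsf x(g\gamma)$ have the same support. By Lemma 2.1(b), they lie in the same stratum and have the same image under $q$. This has two consequences.

- The projection $e_\Theta=1_{\mathcal X_\Theta}(\mathsf x)$ commutes with $\lambda$, $\rho$ and $T$.
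- On $e_\Theta\mathcal K$, every bounded Borel function of $\mathsf y:=q(\mathsf x)$ commutes with $\rho$.

**Step 3: normal parts.** A representation or anti-representation $\theta$ of $\widetilde M_0$ extends to the full C\*-crossed product, and then to its bidual. This bidual has $\widetilde M$ as a direct summand. Let $\bar\theta$ be the restriction of the extension to that summand. It is normal, possibly non-unital, and takes values in $\theta(\widetilde M_0)''$. We use three standard properties.

- An operator intertwining $\theta_1$ and $\theta_2$ also intertwines $\bar\theta_1$ and $\bar\theta_2$.
- We have $\overline{\theta\circ\alpha_h}=\bar\theta\circ\alpha_h$.
- If $\|\theta(z)\xi\|\le\|z\|_2$ for all $z\in\widetilde M_0$, then $z\mapsto\bar\theta(z)\xi$ is the $\|\cdot\|_2$-continuous extension of $z\mapsto\theta(z)\xi$. Indeed, the vector functional of $\xi$ is dominated by the trace, so it is supported on the summand $\widetilde M$.

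The vectors $\xi^e$ and $T_h\xi^e$ are represented by contractions, so the last property applies to them. The cocycle identity gives
$$w_{ha_n}=w_h\alpha_h(w_{a_n})=w_{a_n}\alpha_{a_n}(w_h).$$
Therefore
$$\xi^h=\bar\lambda(w_h)T_h\xi^e=\bar\rho(w_h)\xi^e .\tag{6}$$
The operator $\bar\rho(w_h)$ is a partial isometry that commutes with $e_\Theta$, and its initial projection $\bar\rho(p)$ fixes $\xi^e$. Hence $\|e_\Theta\xi^h\|=\|e_\Theta\xi^e\|$. By (5), this proves (i).

From now on we replace $\mathcal K$ by $e_\Theta\mathcal K$ and $\xi^h$ by $e_\Theta\xi^h$. Identity (6) still holds.

**Step 4: the twisted bimodule and the two isometries.** Put $\mathcal K'=\mathcal K\otimes\mathcal H_F$. Since $\mathcal H_F$ is separable, the Borel calculus of $\mathsf x$ extends, entry by entry, to bounded Borel functions with values in $\mathcal H_F$ or $\mathbb B(\mathcal H_F)$. Define
$$\lambda'(bu_\gamma)=(\lambda(bu_\gamma)\otimes1)\,\sigma_F(\mathsf c(\gamma,\mathsf y)),\qquad \rho'=\rho\otimes1,\qquad T'=T\otimes1 .$$
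By (5) and the cocycle identity for $\mathsf c$, the map $\lambda'$ is a representation of $\widetilde M_0$. It commutes with $\rho'$, because the twist is a function of $\mathsf y$ alone. The relations (4) hold for $\lambda',\rho',T'$.

Define isometries $W_1,W_2:\mathcal K\to\mathcal K'$ by
$$W_1=\zeta_F(\mathsf x),\qquad W_2\xi=\xi\otimes\mathbf 1 .$$
Both intertwine $T$ and $T'$. Moreover,
$$\lambda'(z)W_1=W_1\lambda(z),\qquad \rho'(z)W_2=W_2\rho(z),\qquad W_2^*W_1=\Xi_F(\mathsf x).\tag{7}$$
The first identity follows from (2) and (5), and the other two are immediate. By Step 3, the two intertwining relations also hold for the normal parts.

For $h\in S$ put
$$U_h=\bar\lambda'(w_h)\,\bar\rho'(w_h^*)\,T'_h .$$
The cocycle identity and (4) give $U_gU_h=U_{gh}$ and $U_h^*=U_{h^{-1}}$. So $U$ is a unitary representation on the range of the projection $U_e=\bar\lambda'(p)\bar\rho'(p)$. Put $\eta_1=U_eW_1\xi^e$ and $\eta_2=U_eW_2\xi^e$. By (6) and (7),
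$$U_h\eta_1=\bar\rho'(w_h^*)W_1\xi^h=\bar\rho'(w_h^*)W_1\bar\rho(w_h)\xi^e .$$
This gives the continuity assertion, because $\bar\rho$ and $\bar\rho'$ are normal. It also gives
$$\langle U_h\eta_1,\eta_2\rangle=\langle W_1\xi^h,\bar\rho'(w_h)W_2\xi^e\rangle=\langle W_1\xi^h,W_2\xi^h\rangle=\int_{\mathcal X_\Theta}\Xi_F\,d\nu_h .$$
This proves (ii).

**Step 5: amenability.** Let $F=J$, so that $\mathcal H_F=L^2(P_\Theta/P,m_\Theta)$. For $\varphi\in C(Y)$ and $y\in G/P_\Theta$, let $\varphi_y\in\mathbb B(\mathcal H_F)$ be multiplication by the function $\varphi(\mathsf k(y)\,\cdot\,)$. Then $\varpi(\varphi)=\varphi_{\mathsf y}$ defines a representation of $C(Y)$ on $\mathcal K'$. It commutes with $\rho'$, $T'$ and $\lambda'(\widetilde B)$. Since $\mathsf k(\gamma y)\mathsf c(\gamma,y)=\gamma\mathsf k(y)$, we have
$$\lambda'(u_\gamma)^*\varpi(\varphi)\lambda'(u_\gamma)=\varpi(\varphi\circ\gamma).$$
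We thus obtain a representation of the full crossed product $(C(Y)\otimes B)\rtimes\Gamma$.

The action $\Gamma\curvearrowright G/P$ is topologically amenable, and $B$ is a nuclear C\*-algebra. So this crossed product is nuclear [BO08, Theorems 5.4.1 and 4.3.4]. The von Neumann algebra $\mathcal R\subset\mathbb B(\mathcal K')$ that it generates is therefore injective. Note that $\mathcal R$ commutes with $\rho'$, $T'$ and $\lambda'(L^\infty(\Omega))$.

Restrict $\lambda'$ to the algebraic crossed product of $B$ by $\Gamma$, and let $\theta:M\to\mathcal R$ be the normal part of this restriction. It agrees with $\bar\lambda'|_M$ on $\bar\lambda'(1)\mathcal K'$. By injectivity, $\theta|_{pMp}$ extends to a unital completely positive map
$$\Psi:\mathbb B(pL^2(M))\to\theta(p)\mathcal R\,\theta(p).$$
This map is automatically $pMp$-bimodular.

Let $\eta\in U_e\mathcal K'$ be an invariant unit vector, and set
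$$\psi(\chi\otimes R)=\langle\lambda'(\chi)\Psi(R)\eta,\eta\rangle .$$
This is a state. It is normal on $L^\infty(\Omega)$ and on $pMp$, because $\bar\lambda'(p)\eta=\eta$.

Let $h,v,\chi$ be as in (iii), and put $V=\bar\rho'(w_h^*)T'_h$. Then $V$ commutes with $\mathcal R$, and $V^*V=\bar\rho'(p)$ fixes $\lambda'(\chi)\eta$. We have
$$\lambda'(\alpha_h(\chi))\eta=\lambda'(\alpha_h(\chi))U_h\eta=\theta(v)V\lambda'(\chi)\eta .$$
Hence
$$\psi(\alpha_h(\chi)\otimes vRv^*)=\langle\Psi(R)V\lambda'(\chi)\eta,V\lambda'(\chi)\eta\rangle=\psi(\chi\otimes R).$$
This proves (iii). ∎

## 4. Proof of Theorem C

Put $M=L(\Gamma)$, and suppose that the relative commutant has a nonzero diffuse direct summand $A$, with unit $p$. We apply Section 3 with $B=\mathbb C$, with $\Omega$ a point, and with $\mathcal G=\mathcal U(pMp)$ and $w_u=u$.

Let $C_s$ be the group generated by $\mathcal U(A),\mathcal U(Q_1p),\dots,\mathcal U(Q_sp)$. We claim that for $0\le s\le r$ there are $\nu\in\mathcal L(C_s)$ and $\Theta\subset\Delta$ such that
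$$\nu_e(\mathcal X_\Theta)>0\qquad\text{and}\qquad|\Theta|\ge s+1 .$$
For $s=r$ this contradicts $|\Delta|=r$.

For $s=0$, choose unitaries $u_n\in A$ tending weakly to $0$, and let $\nu$ be a cluster point of $(\mu_{gu_n})_g$. Since $\Gamma$ is discrete, Lemma 2.1(c) gives $\nu_e(\mathcal X_\emptyset)=0$.

Suppose that $\nu$ and $\Theta$ have been found for $s-1$. Apply Proposition 3.1 with $S=\mathcal U(Q_sp)$, $C=C_{s-1}$ and $F=J$. If $U$ had a nonzero invariant vector, part (iii) would give a $Q_sp$-central state on $\mathbb B(pL^2(M))$ that is normal on $Q_sp$. Then $Q_s$ would have an amenable direct summand [Co76].

So $U$ has no nonzero invariant vector, and the closed convex hull of $U(S)\eta_1$ contains $0$. The coefficient in (ii) is nonnegative. Hence there are $h_n\in S$ with
$$\int_{\mathcal X_\Theta}\Xi_J\,d\nu_{h_n}\to0 .$$
Along a free ultrafilter, put
$$\nu'_g=\lim_n\nu_{gh_n},\qquad \vartheta=\lim_n\big(\nu_{h_n}|_{\mathcal X_\Theta}\big).$$
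Then $\nu'\in\mathcal L(C_s)$ and $\vartheta\le\nu'_e$. The measure $\vartheta$ lives on $\overline{\mathcal X_\Theta}$, and by (i) its mass is $\nu_e(\mathcal X_\Theta)>0$. By Lemma 2.2 we have $\int\Xi_J^\Theta\,d\vartheta=0$, so $\vartheta(\mathcal X_\Theta)=0$. Therefore $\nu'_e(\mathcal X_{\Theta'})>0$ for some $\Theta'\supsetneq\Theta$. ∎

## 5. Proof of Theorem A

Keep $M=B\rtimes\Gamma$ and $p$ as in Section 3. Say that a sequence $v_n\in\mathcal U(pMp)$ *escapes in every coordinate* if, for every $j\in J$ and every compact $D\subset G_j$,
$$\sum_{\gamma\in\Gamma:\ \gamma_j\in D}\|E_B(v_nu_\gamma^*)\|_2^2\to0 .$$
We prove the following strengthening of Theorem A.

**Theorem 5.1.** *Let $\Lambda<H$ be a lattice and let $\pi:C^*_r(\Lambda)\to pMp$ be a unital $*$-homomorphism. Then there is a map $f:I\to J$ satisfying (1). If $\pi(\Lambda)'\cap pMp$ contains a sequence of unitaries that escapes in every coordinate, then $f$ can be chosen so that all the inequalities (1) are strict.*

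### The induced cocycle

Let $\Omega=H/\Lambda$, with its invariant probability measure. Choose a Borel section $\mathsf t:\Omega\to H$, and put
$$\kappa(h,\omega)=\mathsf t(h\omega)^{-1}h\,\mathsf t(\omega)\in\Lambda .$$
Let $\mathcal V$ be the unitary group of $\pi(\Lambda)'\cap pMp$. The group $\mathcal G=H\times\mathcal V$ acts on $\Omega$ through $H$, and
$$w_{(h,v)}(\omega)=\pi\big(\kappa(h,h^{-1}\omega)\big)\,v$$
is a cocycle as in Section 3. The map $H\ni h\mapsto w_h$ is $\|\cdot\|_2$-continuous. Indeed, it is the orbit map of the constant function $p$ in the representation of $H$ induced from $\pi$.

**Lemma 5.2.** *Let $S<H$ be a closed subgroup that is a simple group. Let $C<\mathcal G$ commute with $S$, and let $\nu\in\mathcal L(C)$. Then for all $\Theta$ and $F$ the limit*
$$\ell_S(\nu,\Theta,F)=\lim_{h\to\infty\text{ in }S}\ \int_{\mathcal X_\Theta}\Xi_F\,d\nu_h$$
*exists. Moreover,*
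$$\ell_S(\nu,\Theta,\emptyset)=\nu_e(\mathcal X_\Theta),\qquad \ell_S(\nu,\Theta,J)=0 .$$

*Proof.* By Proposition 3.1(ii), $U$ is strongly continuous on the cyclic subspace of $\eta_1$. By the Howe–Moore theorem [HM79], $U_h\eta_1$ converges weakly to an invariant vector as $h\to\infty$. So the limit exists. Its value for $F=\emptyset$ is given by Proposition 3.1(i).

Suppose that the limit is nonzero for $F=J$. Then Proposition 3.1(iii) gives a state $\psi$. Let $Y_H$ be the quotient of $H$ by a minimal parabolic subgroup. An orbit map gives an equivariant homomorphism $C(Y_H)\to\ell^\infty(\Lambda)\subset\mathbb B(\ell^2\Lambda)$. Compose it with an Arveson extension of $\pi$. We obtain a unital completely positive map $\iota:C(Y_H)\to\mathbb B(pL^2(M))$ such that
$$\iota(\varphi\circ t^{-1})=\pi(t)\iota(\varphi)\pi(t)^*\qquad(t\in\Lambda).$$
Since $\psi$ is normal on $L^\infty(\Omega)$, there is a probability measure $\mathsf P$ on $\Omega\times Y_H$ with
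$$\int\chi\otimes\varphi\,d\mathsf P=\psi(\chi\otimes\iota(\varphi)).$$

Fix $h\in S$. For $t\in\Lambda$, apply (3) with $v=\pi(t)$ and with $\chi$ supported on $\{\omega:\kappa(h,\omega)=t\}$. Summing over $t$ shows that $\mathsf P$ is invariant under
$$(\omega,y)\mapsto(h\omega,\kappa(h,\omega)y).$$
Its image under $(\omega,y)\mapsto\mathsf t(\omega)y$ is then an $S$-invariant probability measure on $Y_H$. But the stabilizer in $H$ of a probability measure on $Y_H$ is amenable [Mo79], while $S$ is closed and nonamenable. This is a contradiction. ∎

### A chain of subgroups

**Lemma 5.3.** *Let $S_1$ be a simple group of rank $r$. There are closed simple subgroups $S_1\supset S_2\supset\dots\supset S_r$ and elements $a_s\in S_s$ such that $a_s^n\to\infty$ as $n\to\infty$, and $a_s$ commutes with $S_{s+1}$ for $s<r$.*

*Proof.* The restricted Dynkin diagram is a tree. Remove one leaf at a time, and number the simple roots $\beta_1,\dots,\beta_r$ accordingly. Then each set $\{\beta_s,\dots,\beta_r\}$ is connected. The standard Levi subalgebra with these simple roots therefore has exactly one noncompact simple ideal.

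Let $S_s$ be the analytic subgroup of this ideal. It is closed and has finite centre, because $S_1$ has finite centre. Its Lie algebra is generated by the root spaces of $\pm\beta_s,\dots,\pm\beta_r$, so the groups $S_s$ decrease.

The span of the coroots of $\beta_s,\dots,\beta_r$ has dimension $r-s+1$. It therefore contains a nonzero element annihilated by $\beta_{s+1},\dots,\beta_r$. Let $a_s$ be its exponential. ∎

**Lemma 5.4.** *Fix $i\in I$. Let $C<\mathcal G$ commute with $H_i$, let $\nu\in\mathcal L(C)$, and suppose that $\nu_e(\mathcal X_\Theta)>0$. Then there are $\nu'\in\mathcal L(H_iC)$, $\Theta'\supset\Theta$ and $j\in J$ such that*
$$\nu'_e(\mathcal X_{\Theta'})>0\qquad\text{and}\qquad|\Theta'_j|\ge|\Theta_j|+\operatorname{rk}H_i .$$

*Proof.* Put $r=\operatorname{rk}H_i$ and apply Lemma 5.3 to $S_1=H_i$. Let $C_s$ be the group generated by $C$ and $a_1,\dots,a_{s-1}$. For $s\le r$ it commutes with $S_s$.

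Start with $\nu^1=\nu$, $\Theta^1=\Theta$ and $F_0=\emptyset$. Suppose that, for some $s\le r$, we have $\nu^s\in\mathcal L(C_s)$, $\Theta^s$ and $F_{s-1}$ with
$$\ell_{S_s}(\nu^s,\Theta^s,F_{s-1})>0 .\tag{8}$$
This holds for $s=1$ by Lemma 5.2. Choose a maximal set $F_s\supset F_{s-1}$ such that
$$c:=\ell_{S_s}(\nu^s,\Theta^s,F_s)>0 .$$
By Lemma 5.2, $F_s\ne J$.

Along a free ultrafilter on $\mathbb N$, define
$$\nu^{s+1}_g=\lim_n\nu^s_{ga_s^n}\quad(g\in\mathcal G),\qquad \vartheta_h=\lim_n\big(\nu^s_{ha_s^n}|_{\mathcal X_{\Theta^s}}\big)\quad(h\in S_s).$$
Then $\nu^{s+1}\in\mathcal L(C_{s+1})$. The measure $\vartheta_h$ lives on $\overline{\mathcal X_{\Theta^s}}$ and satisfies $\vartheta_h\le\nu_h^{s+1}$. Since $ha_s^n\to\infty$ in $S_s$, Lemma 2.2 gives
$$\int\Xi_F^{\Theta^s}\,d\vartheta_h=\ell_{S_s}(\nu^s,\Theta^s,F)\qquad(F\subset J,\ h\in S_s).$$
The right side equals $c$ for $F=F_s$. By maximality, it equals $0$ for $F=F_s\cup\{j\}$ with $j\notin F_s$.

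Call a set $\Theta'\supset\Theta^s$ *admissible* if
$$\Theta'_j=\Theta^s_j\ \text{ for } j\in F_s,\qquad \Theta'_j\supsetneq\Theta^s_j\ \text{ for } j\notin F_s .$$
We have just shown that the measure $\Xi_{F_s}^{\Theta^s}\vartheta_h$ has mass $c$ and is carried by the admissible strata. Hence
$$\sum_{\Theta'\text{ admissible}}\ \int_{\mathcal X_{\Theta'}}\Xi_{F_s}\,d\nu_h^{s+1}\ \ge\ c\qquad\text{for all }h\in S_s .\tag{9}$$

If $s<r$, let $h\to\infty$ in $S_{s+1}$ in (9). We obtain an admissible $\Theta^{s+1}$ for which (8) holds at stage $s+1$. If $s=r$, take $h=e$ in (9). We obtain an admissible $\Theta^{r+1}$ with $\nu_e^{r+1}(\mathcal X_{\Theta^{r+1}})>0$.

Finally choose $j\in J\setminus F_r$. The sets $F_s$ increase, so $j$ lies in none of them. Therefore
$$\Theta^1_j\subsetneq\Theta^2_j\subsetneq\dots\subsetneq\Theta_j^{r+1}.$$
Take $\nu'=\nu^{r+1}$ and $\Theta'=\Theta^{r+1}$. ∎

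*Proof of Theorem 5.1.* Start with $\nu=\mu\in\mathcal L(\mathcal V)$ and $\Theta=\emptyset$. Apply Lemma 5.4 to the factors $H_i$ one after another. At each stage, let $C$ be the product of $\mathcal V$ and the factors already used. Let $f(i)$ be the index $j$ obtained for $H_i$. The final set $\Theta'$ satisfies
$$\operatorname{rk}G_j\ \ge\ |\Theta'_j|\ \ge\ |\Theta_j|+\sum_{f(i)=j}\operatorname{rk}H_i\qquad(j\in J).$$
This proves (1).

If $v_n\in\mathcal V$ escapes in every coordinate, start instead with a cluster point $\nu$ of $(\mu_{gv_n})_g$. By Lemma 2.1(c), there is $\Theta$ with $\nu_e(\mathcal X_\Theta)>0$ and $|\Theta_j|\ge1$ for every $j$. The same argument then gives strict inequalities. ∎

*Proof of Corollary B.* A stable isomorphism embeds a nonzero direct summand of each algebra into a matrix algebra over the other. So Theorem A applies in both directions, and $\operatorname{rk}H=\operatorname{rk}G$. All the inequalities (1) are then equalities, so $f$ is surjective and $|I|\ge|J|$. By symmetry $|I|=|J|$, and $f$ is a rank-preserving bijection.

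The last two assertions follow from Theorem A, from $\operatorname{rk}\mathrm{SL}_n(\mathbb R)=n-1$, and from the inclusions $\mathrm{SL}_m(\mathbb Z)\subset\mathrm{SL}_n(\mathbb Z)$ for $m\le n$. ∎

## 6. Proof of Theorem D

Lattices in centre-free simple groups are ICC. So the algebras in parts 1 and 2 are II$_1$ factors. We write $\prec$ for Popa's intertwining relation, and we use two known facts.

**(F1)** Let $Q,B_1,\dots,B_n$ be subalgebras of a separable tracial von Neumann algebra $M$, with $Q\not\prec_MB_j$ for every $j$. Then there are $v_k\in\mathcal U(Q)$ such that $\|E_{B_j}(av_kb)\|_2\to0$ for all $a,b\in M$ and all $j$. See [Po06] and [IPP08, proof of Theorem 4.3].

**(F2)** Let $Q,R$ be tensor factors of an arbitrary factor $M$. Then $Q\prec_MR$ if and only if $Q\sim D$ for some tensor factor $D$ of $R$. The relation $\sim$ is an equivalence relation, and $Q\sim R$ if and only if $Q^c\sim R^c$. See [OP04, Proposition 12] and [IM19, Section 3].

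**Part 1.** Put $M=L^\infty(Z)\rtimes\Gamma$, where $\Gamma$ is a lattice in the simple group $G$. Suppose that $M=Q\bar\otimes Q^c$ with both factors of type II$_1$. Neither of them intertwines into the abelian algebra $L^\infty(Z)$. By (F1), there are $v_k\in\mathcal U(Q)$ and $v_k'\in\mathcal U(Q^c)$ all of whose Fourier coefficients tend to $0$ in $\|\cdot\|_2$.

Consider the embedding
$$\pi:M\to M\bar\otimes M,\qquad \pi(ab)=a\otimes b\quad(a\in Q,\ b\in Q^c).\tag{10}$$
Its range commutes with the unitaries $v'_k\otimes v_k$. We have
$$M\bar\otimes M=L^\infty(Z\times Z)\rtimes(\Gamma\times\Gamma),$$
and these unitaries escape in both coordinates of $G\times G$. Theorem 5.1, applied to $\pi|_{C^*_r(\Gamma)}$, gives $\operatorname{rk}G<\operatorname{rk}G$. This is a contradiction.

**Part 2.** Put $M_j=L(\Gamma_j)$ and $M=M_1\bar\otimes\cdots\bar\otimes M_n$, where $\Gamma_j$ is a lattice in $G_j$. We use induction on $n$. The case $n=0$ is trivial.

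Suppose that $Q\not\prec_MM_j^c$ and $Q^c\not\prec_MM_j^c$ for every $j$. By (F1), there are sequences $v_k\in\mathcal U(Q)$ and $v'_k\in\mathcal U(Q^c)$ that escape in every coordinate. Then $v'_k\otimes v_k\in M\bar\otimes M$ escapes in all $2n$ coordinates, and it commutes with the range of the embedding (10).

Choose $j_0$ with $\operatorname{rk}G_{j_0}$ maximal. Theorem 5.1, applied to $\pi|_{C^*_r(\Gamma_{j_0})}$, gives $\operatorname{rk}G_{j_0}<\operatorname{rk}G_j$ for some $j$. This is impossible.

So, after exchanging $Q$ and $Q^c$ if necessary, we have $Q\prec_MM_j^c$ for some $j$. By (F2), $Q\sim D$ for a tensor factor $D$ of $M_j^c$. By induction, $Q\sim\bar\otimes_{l\in E}M_l$ for some set $E$. Then also $Q^c\sim\bar\otimes_{l\notin E}M_l$.

**Part 3.** Identify the two tensor products and call the result $M$. Put $N_i=L(\Lambda_i)$ and $M_j=L(\Gamma_j)$. For a finite set $E$ of indices, put $M_E=\bar\otimes_{j\in E}M_j$.

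The state-preserving expectations onto the algebras $M_E$ converge to the identity, pointwise in norm on $M_*$. By [IM19, Proposition 2.5], the $M$-bimodule $L^2(M)$ is therefore weakly contained in $\bigoplus_EL^2\langle M,M_E\rangle$.

Fix $i$. As an $N_i$-bimodule, $L^2(M)$ contains $L^2(N_i)$. The factor $N_i$ has property (T), because $\Lambda_i$ does [CJ85]. Hence $L^2(N_i)$ is contained in $L^2\langle M,M_E\rangle$ for some finite $E$. This means that $N_i\prec_MM_E$ [IM19, Theorem 2.4].

By (F2) and part 2, $N_i\sim M_{E'}$ for some $E'\subset E$. By part 1, $E'$ consists of a single index, which we call $f(i)$. By symmetry, each $M_j$ is equivalent to some $N_i$.

A diffuse tensor factor never intertwines into its relative commutant [Is17, Lemma 4.4]. So distinct $N_i$ are inequivalent, and so are distinct $M_j$. Hence $f$ is a bijection. Finally, $N_i\sim M_{f(i)}$ implies that these two factors are stably isomorphic. ∎

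Together, Corollary B and Theorem D show that for $E\subset\{3,4,\dots\}$ and arbitrary faithful normal states $\varphi_n$, the factor $\bar\otimes_{n\in E}\big(L(\mathrm{PSL}_n(\mathbb Z)),\varphi_n\big)$ determines the set $E$.
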